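\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{On convex influences and Dvoretzky's theorem in the $\ell$-position}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every symmetric convex set $K\subseteq\R^n$ of Gaussian measure $a$, whose convex
influences are at most $\delta$ in all directions, satisfies
\[ \frac{d}{dt}\Big|_{t=1}\gamma_n(tK)\geq c\,a(1-a)\log\frac{ea}{\delta}, \]
where $c>0$ is an absolute constant. This is the sharp Kahn--Kalai--Linial inequality conjectured by
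De, Nadimpalli and Servedio. As a consequence, for every $n$-dimensional normed space in the
$\ell$-position, a random subspace of dimension $c\varepsilon\log n/\log(1/\varepsilon)$ is
$(1+\varepsilon)$-spherical. This removes the unconditionality assumption from a theorem of
Tikhomirov. A version without symmetry shows that convex sets can be weakly learned in polynomial time
with the optimal advantage $c\log n/\sqrt n$, which improves upon the estimate of De and Servedio.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This note concerns the rate at which the Gaussian measure of a convex set grows under dilation.
The model for the question is the theorem of Kahn, Kalai and Linial \cite{KKL}: if every variable of a
balanced Boolean function has influence at most $\delta$, then the sum of the influences is at least
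$c\log(1/\delta)$.\footnote{The letters $c,C,c',\ldots$ stand for positive absolute constants, whose
values may change at each occurrence.} For a monotone function this sum is the derivative of its mean
with respect to the bias. Hence a monotone property with no influential variable has a sharp
threshold; see \cite{Tal} and \cite{FK}.

De, Nadimpalli and Servedio \cite{DNS} developed a parallel theory in Gauss space, where symmetric
convex sets play the role of monotone functions. Let $Z$ be a standard Gaussian vector in $\R^n$ and
let $\gamma_n$ be its law. Up to a normalizing factor $\sqrt2$, the {\it convex influence} of a
direction $\theta\in S^{n-1}$ on $K$ and the {\it total influence} of $K$ are
\[ \Inf_\theta(K)=\E\,\one_K(Z)\big(1-\langle Z,\theta\rangle^2\big),\qquad
I(K)=\sum_{i=1}^n\Inf_{e_i}(K)=\frac{d}{dt}\Big|_{t=1}\gamma_n(tK). \]
Write $v=\gamma_n(K)(1-\gamma_n(K))$. It was shown in \cite{DNS}, by means of the Gaussian
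isoperimetric inequality, that $I(K)\geq cv\sqrt{\log(v/\delta)}$ when all influences are at most
$\delta\leq cv$. The same authors conjectured that the square root can be removed. Our first result
confirms the conjecture.

\begin{theorem}\label{thm:kkl}
Let $K\subseteq\R^n$ be a symmetric convex set with $\gamma_n(K)=a\in(0,1)$, and let
$\delta=\max_{\theta\in S^{n-1}}\Inf_\theta(K)$. Then
\[ I(K)\geq c\,a(1-a)\log\frac{ea}{\delta}. \]
In particular, some direction has influence at least $c\,a(1-a)(\log n)/n$.
\end{theorem}

The same square root is responsible for the dependence on $\varepsilon$ in the randomized Dvoretzky
theorem. Call a subspace of $(\R^n,\|\cdot\|)$ {\it $(1+\varepsilon)$-spherical} if the maximum of the
norm on its Euclidean unit sphere is at most $1+\varepsilon$ times the minimum. By V.~Milman's theorem
\cite{Mil}, as refined by Gordon \cite{Go} and Schechtman \cite{Sch1}, in John's position most
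subspaces of dimension $c\varepsilon^2\log n$ have this property. For $\ell_\infty^n$ the correct
dimension is larger, of order $\varepsilon\log n/\log(1/\varepsilon)$; see \cite{Sch2} and \cite{Tik1}.
Tikhomirov \cite{Tik2} showed that the larger estimate can fail in John's position, but that it holds
in the $\ell$-position for spaces with a $1$-unconditional basis. Recall that the norm is in the
{\it $\ell$-position} if the identity minimizes $\E\|TZ\|^2$ over $T\in SL_n$. Paouris and Valettas
\cite{PV2} then obtained the larger estimate for every norm, in a position which they constructed for
this purpose through the Alon--Milman theorem. These works leave open the case of a general norm in
the $\ell$-position, and we settle it here.

\begin{theorem}\label{thm:dvo}
Let $n\geq2$ and let $\|\cdot\|$ be a norm on $\R^n$ in the $\ell$-position. Then
\[ \Prob\big(\big|\|Z\|-\E\|Z\|\big|>\varepsilon\,\E\|Z\|\big)\leq Cn^{-c\varepsilon},\quad
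0<\varepsilon<1,\qquad\text{and}\qquad \Var\|Z\|\leq\frac{C(\E\|Z\|)^2}{\log^2n}. \]
If $0<\varepsilon<1/2$ and $k\leq c\varepsilon\log n/\log(1/\varepsilon)$, then a Haar-distributed
$k$-dimensional subspace is $(1+\varepsilon)$-spherical with probability at least
$1-Cn^{-c\varepsilon}$. The same conclusions hold if the identity minimizes $\E\|TZ\|$ over $SL_n$.
\end{theorem}

This is a statement about typical subspaces. For the existence of one almost Euclidean section, Klartag
and Moshe \cite{KM} have recently proved a polynomial dependence on $1/\varepsilon$, using a different
random model.

Our third result comes from learning theory. De and Servedio \cite{DS} gave a polynomial time algorithm
which predicts membership in an unknown convex set, under the Gaussian measure, with probability
$\frac12+c/\sqrt n$. They also proved that polynomially many membership queries cannot yield an
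advantage larger than $O(\log n/\sqrt n)$. For monotone Boolean functions the corresponding gap was
closed by O'Donnell and Wimmer \cite{OW}. We close it for convex sets, with no symmetry assumption.

\begin{theorem}\label{thm:learn}
There is a polynomial time algorithm with the following property. Let $n\geq C$ and let
$K\subseteq\R^n$ be convex. Given polynomially many independent copies of $(Z,\one_K(Z))$, the algorithm
outputs a ball or a slab $H$ such that, with probability at least $2/3$,
\[ \gamma_n(K\triangle H)\leq\frac12-\frac{c\log n}{\sqrt n}. \]
\end{theorem}

Our approach comes from the work of Paouris and Valettas on subspaces of $L_p$ \cite{PV1}. Their idea
is that in an isotropic position a gradient should not be replaced by the Lipschitz constant. They keep
it inside a Gaussian inequality of Pisier \cite{Pis}, bound a low moment by isotropy, and pass to high
moments by the logarithmic Sobolev inequality. In their setting, Lewis' isotropic measure provides a
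formula for the gradient. A general convex set has no such formula, and we use instead the isotropy of
the Gaussian measure conditioned on the set. It makes the second moments of a suitable gradient field
small in every direction. We then pass to high moments, with an order chosen separately for each range
of Hermite degrees. Sudakov's minoration turns these directional bounds into a bound in an arbitrary
norm (Proposition \ref{prop:field}).

Hypercontractivity has been the main tool for influences since \cite{KKL}, and Chatterjee \cite{Cha}
combined it with coverings in his study of maxima of Gaussian fields. The arguments of \cite{Tal},
\cite{KMS}, \cite{Tik2} and \cite{PV2} compare the $L_1$ and $L_2$ norms of partial derivatives in a
distinguished basis. A general convex set need not have a suitable basis, and our proof does not use one.

In Section 2 we fix notation and prove the inequality for gradient fields. Section 3 contains a
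dilation theorem for convex sets which are not necessarily symmetric, and the proof of Theorem
\ref{thm:kkl}. Theorems \ref{thm:dvo} and \ref{thm:learn} are proved in Sections 4 and 5. In Section 6
we discuss optimality and give a partial result on the junta conjecture of \cite{DNS}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background and auxiliary results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $|\cdot|$ for the Euclidean norm and $B_2^n$ for its unit ball. The letter $g$ denotes a
standard normal variable and $\Phi$ is its distribution function. The boundary of a convex set has
measure zero, so all convex sets will be taken closed. A {\it gauge} is the Minkowski functional
$\|\cdot\|$ of a convex set $K$ with $0$ in its interior; it need not be even. Thus
$\|x\|=\max_{t\in K^\circ}\langle t,x\rangle$, where the polar $K^\circ$ is compact. The gradient of a
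gauge belongs to $K^\circ$ wherever it exists.

\subsection{Log-concavity}

The following consequences of the Pr\'ekopa--Leindler inequality will be used often. If $K$ is convex
and $\gamma_n(K)=a>0$, then $t\mapsto\log\gamma_n(tK)$ is concave on $(0,\infty)$. In particular,
\begin{equation}\label{eq:growth}
\gamma_n((1+h)K)\leq a\exp\big(hI(K)/a\big),\qquad h\geq0.
\end{equation}
Given $\theta\in S^{n-1}$, set
\begin{equation}\label{eq:sections}
K_s=\{z\in\theta^\perp: z+s\theta\in K\},\qquad p(s)=\gamma_{n-1}(K_s).
\end{equation}
Then $p$ is log-concave. If $K$ is symmetric, then $p$ is even and nonincreasing on $[0,\infty)$.
Since $\Inf_\theta(K)=\E(p(g)-p(1))(1-g^2)$, in this case we have
\begin{equation}\label{eq:positive}
0\leq\Inf_\theta(K)\leq\gamma_n(K).
\end{equation}
For the Gaussian isoperimetric, concentration and Poincar\'e inequalities we refer to \cite{Led}.

\subsection{Hermite expansions}

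For $u\in L_2(\gamma_n)$ let $\hat u_\alpha$ be its coefficients in the orthonormal Hermite basis, and
let $u_k$ be its component of degree $|\alpha|=k$. The fields $\nabla u_k$ are orthogonal, and
\begin{equation}\label{eq:hermite}
\E|\nabla u_k|^2=k\,\E u_k^2,\qquad \E\langle\nabla\psi,\nabla u_k\rangle=k\,\E\psi u_k
\end{equation}
for every Lipschitz function $\psi$. Here and below, functions are evaluated at $Z$. By
hypercontractivity \cite[Chapter 5]{Jan}, a polynomial $P$ of degree at most $j$ satisfies
\begin{equation}\label{eq:hyper}
\|P\|_{L_r}\leq r^{j/2}\|P\|_{L_2},\qquad r\geq2.
\end{equation}
Let $Z^\theta$ be obtained from $Z$ by replacing its component along $\theta$ with an independent copy,
and define
\[ V_\theta(u)=\tfrac12\E\big(u(Z)-u(Z^\theta)\big)^2. \]
In coordinates where $\theta=e_1$ we have $V_\theta(u)=\sum_{\alpha_1\geq1}\hat u_\alpha^2$. For an
indicator function, $V_\theta(\one_K)=\Prob(Z\in K,\ Z^\theta\notin K)$.

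\subsection{A Gaussian inequality for gradient fields}

We first bound the gauge of a random vector in terms of its one-dimensional marginals.

\begin{lemma}\label{lem:sudakov}
Let $\|\cdot\|$ be a gauge and let $Y$ be a random vector in $\R^n$. For all $q\geq1$ and $r\geq2$,
\[ (\E\|Y\|^2)^{1/2}\leq C\,\E\|Z\|\Big(q^{-1/2}(\E|Y|^2)^{1/2}
+e^{q/r}\sup_{\theta\in S^{n-1}}\|\langle Y,\theta\rangle\|_{L_r}\Big). \]
\end{lemma}

\begin{proof}
Let $w=\E\|Z\|$. Each $t\in K^\circ$ satisfies $w\geq\E\langle t,Z\rangle_+=|t|/\sqrt{2\pi}$. By
Sudakov's minoration \cite[Theorem 3.18]{LT}, $K^\circ$ contains a Euclidean $(Cw/\sqrt q)$-net
$\mathcal N$ with at most $e^q$ elements. Hence
\[ \|Y\|\leq Cwq^{-1/2}|Y|+\Big(\sum_{t\in\mathcal N}|\langle Y,t\rangle|^r\Big)^{1/r}. \]
Take $L_2$ norms, and bound the $L_2$ norm of the last term by its $L_r$ norm.
\end{proof}

The next estimate is our main tool. The field $Y$ in it does not depend on the gauge.

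\begin{proposition}\label{prop:field}
Let $L\geq4$ and let $u\in L_2(\gamma_n)$ satisfy $V_\theta(u)\leq e^{-L}\Var u$ for every
$\theta\in S^{n-1}$. Put $Y=\sum_{k\geq1}k^{-1}\nabla u_k$. Then, for every gauge $\|\cdot\|$,
\begin{equation}\label{eq:field}
(\E\|Y\|^2)^{1/2}\leq\frac{C\,\E\|Z\|}{L}\,(\Var u)^{1/2}.
\end{equation}
Consequently, if $\psi$ is Lipschitz and $\nabla\psi(x)\in\lambda(x)K^\circ$ almost everywhere, where
$\lambda\geq0$ and $K=\{\|\cdot\|\leq1\}$, then
\begin{equation}\label{eq:cov}
\Cov(\psi,u)\leq\frac{C\,\E\|Z\|}{L}\,\|\lambda\|_{L_2}(\Var u)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\Var u=1$ and $\E\|Z\|=1$. Let $j_m=L/(4m)$ for $m\geq1$, and $j_0=\infty$. Write
\[ Y=\sum_{0\leq m\leq L/4}Y_m,\qquad Y_m=\sum_{j_{m+1}<k\leq j_m}k^{-1}\nabla u_k. \]
By \eqref{eq:hermite} we have $\E|Y_m|^2\leq1/j_{m+1}$. Moreover, for any $\theta\in S^{n-1}$, in
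coordinates where $\theta=e_1$,
\[ \E\langle Y_m,\theta\rangle^2=\sum_{j_{m+1}<|\alpha|\leq j_m}
\frac{\alpha_1}{|\alpha|^2}\,\hat u_\alpha^2\leq V_\theta(u)\leq e^{-L}. \]
For $m=0$ we apply Lemma \ref{lem:sudakov} with $r=2$ and $q=j_1=L/4$, and get
\[ (\E\|Y_0\|^2)^{1/2}\leq C\big(4/L+e^{L/8}e^{-L/2}\big). \]
For $1\leq m\leq L/4$ we choose $r=e^m$ and $q=j_me^m$. Then $e^{q/r}\leq e^{L/4}$. Since
$\langle Y_m,\theta\rangle$ is a polynomial of degree at most $j_m$, inequality \eqref{eq:hyper} gives
\[ \|\langle Y_m,\theta\rangle\|_{L_r}\leq e^{mj_m/2}e^{-L/2}=e^{-3L/8}. \]
Lemma \ref{lem:sudakov} now yields
\[ (\E\|Y_m\|^2)^{1/2}\leq C\Big(\frac{e^{-m/2}}{\sqrt{j_mj_{m+1}}}+e^{-L/8}\Big)
\leq C\Big(\frac{4(m+1)e^{-m/2}}{L}+e^{-L/8}\Big). \]
Summing over $m$ we obtain $(\E\|Y\|^2)^{1/2}\leq C/L+CLe^{-L/8}$, which proves \eqref{eq:field}.
Finally, \eqref{eq:hermite} shows that $\Cov(\psi,u)=\E\langle\nabla\psi,Y\rangle\leq\E\lambda\|Y\|$,
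and \eqref{eq:cov} follows from the Cauchy--Schwarz inequality.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Dilates of almost isotropic convex sets}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $K$ be a convex set of positive measure, and let $X$ be distributed as $Z$ conditioned on
$Z\in K$. We say that $K$ is {\it $\eta$-isotropic} if
\[ |\E\langle X,\theta\rangle|\leq\eta\quad\text{and}\quad|\E\langle X,\theta\rangle^2-1|\leq\eta
\qquad\text{for all }\theta\in S^{n-1}. \]
All three theorems of the Introduction will be deduced from the following statement.

\begin{theorem}\label{thm:main}
There are absolute constants $c,\eta_0>0$ such that, if $0<\eta\leq\eta_0$ and $K\subseteq\R^n$ is an
$\eta$-isotropic convex set with $\gamma_n(K)=a$, then $0\in K$ and
\[ \gamma_n((1+h)K)\geq a+c\,h\,a(1-a)\log(1/\eta),\qquad 0\leq h\leq\eta^{1/10}. \]
\end{theorem}

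Until the end of its proof, $K$, $a$ and $\eta$ are as in the theorem, and $\eta_0$ is small enough for
all the numerical comparisons below. We set
\[ \Lambda=\log(1/\eta),\qquad R=\sqrt\Lambda/4,\qquad h_0=\eta^{1/10},\qquad S_h=(1+h)K\setminus K. \]
In order to use Proposition \ref{prop:field} we must bound $V_\theta(\one_K)$. The first step is to
show that parallel sections of $K$ have almost the same measure.

\begin{lemma}\label{lem:flat}
For every $\theta\in S^{n-1}$, the function $p$ of \eqref{eq:sections} satisfies
\[ |p(s)/a-1|\leq\eta^{1/4},\qquad |s|\leq R. \]
In particular, $RB_2^n\subseteq K$.
\end{lemma}

\begin{proof}
The variable $\xi=\langle X,\theta\rangle$ has the log-concave density $\rho=p/a$ with respect to
$\gamma_1$. By the one-dimensional case of Caffarelli's contraction theorem \cite{Caf}, $\xi$ has the
law of $T(g)$ for a Lipschitz function $T$ with $0\leq T'\leq1$. The Poincar\'e inequality gives
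\[ 1-2\eta\leq\Var\xi\leq\E T'(g)^2\leq\E T'(g). \]
Applying it again we get $\E(g-T(g))^2\leq\eta^2+\E(1-T'(g))^2\leq3\eta$. Thus
$\Prob(|g-T(g)|>\eta^{1/3})\leq3\eta^{1/3}$, and for every interval $J$,
\[ |\Prob(\xi\in J)-\gamma_1(J)|\leq4\eta^{1/3}. \]
An interval $J\subseteq[-R-2,R+2]$ of length one has $\gamma_1(J)\geq\eta^{1/24}$. Therefore the
$\gamma_1$-average of $\rho$ over such an interval lies in $[1-\kappa,1+\kappa]$, where
$\kappa=4\eta^{7/24}$.

In particular, each of $[-R-2,-R-1]$ and $[R+1,R+2]$ contains a point at which $\rho\geq1-\kappa$. By
log-concavity, $\rho\geq1-\kappa$ on all of $[-R-1,R+1]$. For the upper bound, suppose that
$0\leq s\leq R$ and $\rho(s)\geq1$; negative $s$ are treated in the same way. For $0\leq t\leq1$ we have
\[ \log\rho(s+t)\geq(1-t)\log\rho(s)+\log(1-\kappa). \]
Average this over $[s,s+1]$ with respect to $\gamma_1$. The Gaussian density decreases there, so the
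mean of $t$ is at most $1/2$. Jensen's inequality gives
$\log(1+\kappa)\geq\frac12\log\rho(s)+\log(1-\kappa)$. Hence $\rho(s)\leq1+5\kappa\leq1+\eta^{1/4}$.

Finally, $K_R$ is nonempty for every $\theta$. So the support function of $K$ is at least $R$ on
$S^{n-1}$, which means that $RB_2^n\subseteq K$.
\end{proof}

Next we show that the sections themselves are close to each other. The form in which we use the
Pr\'ekopa--Leindler inequality is due to Maurey \cite{Mau}.

\begin{lemma}\label{lem:resample}
For every $\theta\in S^{n-1}$ we have $V_\theta(\one_K)\leq3\eta^{1/32}+\gamma_n(S_{h_0})$.
\end{lemma}

\begin{proof}
Fix $s,t\in[-R,R]$, and let $d(z)$ be the distance from $z\in\theta^\perp$ to $K_t$. If $z\in K_s$ and
$z'\in K_t$, then $(z+z')/2\in K_{(s+t)/2}$ and
\[ \Big(e^{d(z)^2/4-|z|^2/2}\,e^{-|z'|^2/2}\Big)^{1/2}\leq e^{-|z+z'|^2/8}. \]
The Pr\'ekopa--Leindler inequality therefore gives
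\[ p(t)\int_{K_s}e^{d^2/4}\,d\gamma_{n-1}\leq p\Big(\frac{s+t}2\Big)^2. \]
With $\tau=\eta^{1/4}$, Lemma \ref{lem:flat} implies that
\[ \int_{K_s}d^2\,d\gamma_{n-1}\leq4\int_{K_s}(e^{d^2/4}-1)\,d\gamma_{n-1}
\leq4a\Big(\frac{(1+\tau)^2}{1-\tau}-(1-\tau)\Big)\leq32\tau. \]
Also, $\Prob(|g|>R)\leq e^{-R^2/2}=\eta^{1/32}$. Integrating in $s,t$ and using Markov's inequality, we find
\[ \Prob\big(Z\in K,\ Z^\theta\notin K+h_0B_2^n\big)\leq2\eta^{1/32}+32\tau/h_0^2\leq3\eta^{1/32}. \]
Since $B_2^n\subseteq K$, we have $(K+h_0B_2^n)\setminus K\subseteq S_{h_0}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:flat} shows that $0\in K$. Let $v=a(1-a)$; we may assume that $v>0$. It is enough to
find one number $h_1$ such that
\begin{equation}\label{eq:goal}
h_0\leq h_1\leq C/\Lambda\qquad\text{and}\qquad\gamma_n(S_{h_1})\geq c\,v\,h_1\Lambda.
\end{equation}
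Indeed, the function $\phi(h)=\log(\gamma_n((1+h)K)/a)$ is concave and vanishes at $0$. By
\eqref{eq:goal} we have $\phi(h_1)\geq c'(1-a)h_1\Lambda$. Hence $\phi(h)\geq c'(1-a)h\Lambda$ on
$[0,h_1]$, and the theorem follows from $e^\phi\geq1+\phi$. We distinguish three cases.

\smallskip
\noindent{\it Case 1: $\gamma_n(S_{h_0})\geq\eta^{1/32}$.} Since $\eta^{1/32}\geq h_0\Lambda$, we may
take $h_1=h_0$.

\smallskip
\noindent{\it Case 2: $v\leq\eta^{1/100}$.} Here it suffices to combine the inradius with isoperimetry,
as in \cite{DNS}. Write $a=\Phi(z)$, so that $|z|\geq\sqrt\Lambda/10$. Take $h_1=1/\Lambda$ and
$t=h_1R=1/(4\sqrt\Lambda)$. Then $(1+h_1)K\supseteq K+tB_2^n$, and the Gaussian isoperimetric
inequality gives $\gamma_n(S_{h_1})\geq\Phi(z+t)-\Phi(z)$. Recall that
\[ 1-\Phi(x+t)\leq e^{-xt}(1-\Phi(x)),\qquad x\geq0. \]
Apply this with $x=z$ if $z>0$, and with $x=|z|-t$ if $z<0$. In both cases $xt\geq1/50$, so
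$\gamma_n(S_{h_1})\geq c\min\{a,1-a\}\geq cv$.

\smallskip
\noindent{\it Case 3: $\gamma_n(S_{h_0})<\eta^{1/32}$ and $v>\eta^{1/100}$.} Let $u=1-\one_K$, so that
$\Var u=v$. By Lemma \ref{lem:resample},
\[ V_\theta(u)\leq4\eta^{1/32}\leq\eta^{1/50}v,\qquad\theta\in S^{n-1}. \]
Thus Proposition \ref{prop:field} applies with $L=\Lambda/50$. Let $\|\cdot\|$ be the gauge of $K$,
which is $(1/R)$-Lipschitz. We have $\E\|Z\|\leq2$, since otherwise Gaussian concentration would give
$v\leq\Prob(\|Z\|\leq1)\leq e^{-R^2/2}=\eta^{1/32}$.

Suppose that $h>0$ satisfies $\gamma_n(S_h)\leq v/2$, and consider
\[ \psi(x)=\min\{1,(\|x\|-1)_+/h\}. \]
This function vanishes on $K$ and equals $1$ outside $(1+h)K$. Hence
\[ \Cov(\psi,u)=a\,\E\psi\geq a\big(1-a-\gamma_n(S_h)\big)\geq v/2. \]
On the other hand, $\nabla\psi\in h^{-1}\one_{S_h}K^\circ$ almost everywhere, so \eqref{eq:cov} gives
\[ \Cov(\psi,u)\leq\frac{C}{\Lambda}\cdot\frac{\gamma_n(S_h)^{1/2}}{h}\cdot v^{1/2}\leq\frac{Cv}{h\Lambda}. \]
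It follows that $h\leq C_1/\Lambda$ for an absolute constant $C_1\geq1$. Therefore $h_1=2C_1/\Lambda$
satisfies $\gamma_n(S_{h_1})>v/2$, and \eqref{eq:goal} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kkl}]
If $\delta\geq\eta_0a$, then \eqref{eq:positive} gives $I(K)\geq\delta\geq\eta_0a$, which is enough.
Otherwise, by symmetry and \eqref{eq:positive}, $K$ is $\eta$-isotropic for every
$\eta\in(\delta/a,\eta_0]$. Letting $h\to0$ in Theorem \ref{thm:main} we get
$I(K)\geq ca(1-a)\log(1/\eta)$. This shows that $\delta>0$, and the first assertion follows on letting
$\eta\to\delta/a$. The second one is clear if $\delta\geq a/\sqrt n$, and otherwise it follows from
the first, because $I(K)\leq n\delta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Random sections in the $\ell$-position}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The $\ell$-position controls the influences only on average over the dilates of the unit ball.
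Log-concavity allows us to pass to a single dilate.

\begin{proof}[Proof of Theorem \ref{thm:dvo}]
Let $q\in\{1,2\}$ and suppose that the identity minimizes $\E\|TZ\|^q$ over $SL_n$. We normalize the
median of $\|Z\|$ to be $1$, so that $1/2\leq\E\|Z\|\leq(\E\|Z\|^2)^{1/2}\leq C$; see
\cite[Section 3.1]{LT}. By adjusting the constants we may assume that $n$ is large. Let $B$ be the unit
ball and set $F(r)=\gamma_n(rB)$.

Let $S$ be a symmetric matrix of trace zero. Changing variables in $\E\|e^{tS}Z\|^q$ and
differentiating at $t=0$, we get $\E\|Z\|^q\langle SZ,Z\rangle=0$. So the matrix
$\E\|Z\|^qZ\otimes Z$ is a multiple of the identity. Its trace is $(n+q)\E\|Z\|^q$, by homogeneity.
Hence, for every $\theta\in S^{n-1}$,
\begin{equation}\label{eq:position}
\int_0^\infty qr^{q-1}\Inf_\theta(rB)\,dr=\E\|Z\|^q\big(\langle Z,\theta\rangle^2-1\big)
=\frac qn\,\E\|Z\|^q\leq\frac Cn.
\end{equation}

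\noindent{\it Claim.} If $r\geq1/2$ and $F(r)\geq n^{-1/10}$, then $rF'(r)\geq cF(r)(1-F(r))\log n$.

\smallskip
\noindent{\it Proof of Claim.} Since $rF'(r)=I(rB)$, we may assume that $I(rB)\leq F(r)\log n$. Let
$h=n^{-1/2}$. By \eqref{eq:growth} we have $F((1+h)r)-F(r)\leq2h\log n$. Fix $\theta$. The integrand in
\eqref{eq:position} is nonnegative, so there is $r'\in[r,(1+h)r]$ with $\Inf_\theta(r'B)\leq C/(nh)$.
By the Cauchy--Schwarz inequality,
\[ \Inf_\theta(rB)\leq\Inf_\theta(r'B)+\sqrt{2(F(r')-F(r))}\leq\frac C{nh}+2\sqrt{h\log n}\leq n^{-1/5}. \]
The Claim now follows from Theorem \ref{thm:kkl}, applied to $rB$.

\smallskip
The Claim says that the derivative of $\log(F/(1-F))$ with respect to $\log r$ is at least $c\log n$.
Integrating from $r=1$, where $F=1/2$, we obtain
\[ 1-F(r)\leq r^{-c\log n}\quad(r\geq1),\qquad
F(r)\leq\max\{r^{c\log n},n^{-1/10}\}\quad(1/2\leq r\leq1). \]
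Consequently $\Prob(|\|Z\|-1|>\varepsilon)\leq2n^{-c\varepsilon}$ for $0<\varepsilon<1$, and
$\E(\|Z\|-1)^2\leq C/\log^2n$. This proves the variance estimate and shows that
$|\E\|Z\|-1|\leq C/\log n$. So we may replace the median by the mean, at the cost of changing the constants.

The statement on sections follows by the usual net argument \cite[Lemmas 2.6 and 4.1]{MS}. Let $G$ be
an $n\times k$ standard Gaussian matrix, and take a $c\varepsilon$-net of $S^{k-1}$ with at most
$(C/\varepsilon)^k$ points. Apply the concentration estimate at each point of the net, both to
$\|\cdot\|$ and to the Euclidean norm, which is also in the $\ell$-position. Outside an event of
probability $C(C/\varepsilon)^kn^{-c\varepsilon}\leq Cn^{-c'\varepsilon}$, each of the functions
$\|Gx\|$ and $|Gx|$ varies on $S^{k-1}$ by a factor of at most $1+\varepsilon/3$. The range of $G$,
which is Haar-distributed, is then $(1+\varepsilon)$-spherical.
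\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weak learning of convex sets}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We follow the scheme of \cite{OW} and \cite{DS}: either one direction predicts membership in $K$, or
the distance from the origin does. Let $D=r_0B_2^n$ be the ball of Gaussian measure $1/2$.

\begin{lemma}\label{lem:ball}
Let $K$ be convex, with $0\in K$ and $\gamma_n(K)\geq1/4$, and let $t=1+n^{-1/2}$. Then
\[ \tfrac12-\gamma_n(K\triangle D)\geq c\big(\gamma_n(tK)-\gamma_n(K)\big). \]
\end{lemma}

\begin{proof}
Let $\alpha(r)$ be the proportion of the sphere $rS^{n-1}$ which lies in $K$. This function is
nonincreasing. With $\beta=\alpha(|Z|)-\alpha(r_0)$ we have
\[ A:=\tfrac12-\gamma_n(K\triangle D)=\E\,\alpha(|Z|)\operatorname{sgn}(r_0-|Z|)=\E|\beta|. \]
For $s\geq1$ let $\ell_s=s^ne^{-(s^2-1)|Z|^2/2}$, the density of the law of $Z/s$ with respect to
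$\gamma_n$. Then
\[ \Delta_s:=\gamma_n(sK)-\gamma_n(K)=\E\beta\ell_s-\E\beta. \]
Take $s=(2t^2-1)^{1/2}$. We need three estimates. First,
$\ell_t^2=(t^2/s)^n\ell_s\leq C\ell_s$, because $t^4/s^2\leq1+9/n$. Second,
$\ell_s\leq\exp((s^2-1)(n-|Z|^2)/2)\leq C$ when $|Z|\geq r_0$, because $r_0^2\geq n-C\sqrt n$. Third,
$s\leq2t-1$, so log-concavity gives $\gamma_n(sK)\leq\gamma_n(tK)^2/\gamma_n(K)$ and hence
$\Delta_s\leq8\Delta_t$.

Since $\beta_-$ vanishes when $|Z|<r_0$, the last two estimates yield
\[ \E\beta_+\ell_s=\Delta_s+\E\beta+\E\beta_-\ell_s\leq8\Delta_t+CA. \]
By the first estimate and the Cauchy--Schwarz inequality,
\[ \Delta_t\leq A+\E\beta_+\ell_t\leq A+C\sqrt{A(\Delta_t+A)}. \]
This forces $\Delta_t\leq C'A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:learn}]
Let $m=\E\one_K(Z)Z$ and $M=\E\one_K(Z)({\rm Id}-Z\otimes Z)$. By Chebyshev's inequality, with
probability $1-O(1/n)$ the empirical versions of $m$ and $M$, computed from $n^5$ examples, have error
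at most $1/n$ in the Euclidean and Hilbert--Schmidt norms respectively. From them the algorithm
computes unit vectors $\theta_1,\theta_2$ with
\[ \langle m,\theta_1\rangle\geq|m|-3/n,\qquad|\langle M\theta_2,\theta_2\rangle|\geq\|M\|_{\rm op}-3/n. \]
Let $\mathcal H$ consist of $D$ and all slabs $\{x:\langle x,\theta_i\rangle\in J\}$, where $i=1,2$ and
$J$ is an interval, possibly empty or unbounded. The algorithm draws $n^3$ new examples and outputs a
member of $\mathcal H$ with the fewest errors on them. This takes polynomial time. The class
$\mathcal H$ has bounded VC dimension, so with probability $1-o(1)$ all the empirical error rates are
within $1/n$ of the true ones. It remains to show that some $H\in\mathcal H$ has the required error.

If $\gamma_n(K)\notin[1/4,3/4]$, take $H=\emptyset$ or $H=\R^n$. Otherwise let $\eta=n^{-1/8}$. If $K$
is $\eta$-isotropic, then Theorem \ref{thm:main} with $h=n^{-1/2}$ and Lemma \ref{lem:ball} show that
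$H=D$ works. If it is not, then $|m|>\eta/4$ or $\|M\|_{\rm op}>\eta/4$. So, for one of the two
directions $\theta_i$, the function $p$ of \eqref{eq:sections} satisfies $|\E p(g)g|\geq\eta/8$ or
$|\E p(g)(g^2-1)|\geq\eta/8$. By Bessel's inequality,
\[ \E|p(g)-\tfrac12|\geq\E(p(g)-\tfrac12)^2\geq\eta^2/128. \]
The set $J=\{p\geq1/2\}$ is an interval, since $p$ is log-concave. The corresponding slab has error
$\frac12-\E|p(g)-\frac12|\leq\frac12-cn^{-1/4}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further remarks}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\noindent{\bf 1. Optimality.} The centered cube of Gaussian measure $1/2$ has total influence of order
$\log n$, and every direction has influence of order $(\log n)/n$. So both assertions of Theorem
\ref{thm:kkl} are sharp up to the constant. The space $\ell_\infty^n$ is in the $\ell$-position, and it
shows that the estimates of Theorem \ref{thm:dvo} cannot be improved; see \cite{Sch2} and \cite{Tik1}.
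Theorem \ref{thm:learn} matches the impossibility result of \cite{DS}.

\bigskip
\noindent{\bf 2. Sets with enough symmetries.} Suppose that a symmetric convex set $K$ is invariant
under an irreducible subgroup of $O(n)$. Then $\Inf_\theta(tK)=I(tK)/n$ for all $\theta$ and all $t>0$,
and Theorem \ref{thm:kkl} gives
\[ I(tK)\geq c\,\gamma_n(tK)(1-\gamma_n(tK))\log n. \]
Thus $\gamma_n(tK)$ passes from $\varepsilon$ to $1-\varepsilon$ while $\log t$ increases by at most
$C\log(1/\varepsilon)/\log n$. This is the Gaussian counterpart of the theorem of Friedgut and Kalai \cite{FK}.

\bigskip
\noindent{\bf 3. Approximation by cylinders.} In analogy with Friedgut's junta theorem \cite{Fr}, it is
also conjectured in \cite{DNS} that a symmetric convex set $K$ agrees, outside a set of measure
$\varepsilon$, with a symmetric convex cylinder over a subspace of dimension
$\exp(CI(K)/\varepsilon)$. We do not prove this conjecture. For fixed $\varepsilon$, however, our
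method gives the conjectured exponent up to a squared logarithm. Related dimension-free approximations
of norms, with larger bounds on the dimension, follow from the sparsification of Gaussian suprema in
\cite{DNOS} and its refinement by Nadimpalli. We write $\E_V$ for the conditional expectation given
the orthogonal projection of $Z$ onto $V$.

\begin{proposition}\label{prop:junta}
Let $f$ be a gauge on $\R^n$ and let $0<\varepsilon<1/2$. There is a subspace $V$ with
$\dim V\leq\exp(C\varepsilon^{-1}\log^2(1/\varepsilon))$ such that $\E|f-\E_Vf|\leq C\varepsilon\,\E f$.
\end{proposition}

\begin{proof}
Let $\E f=1$, so that $|\nabla f|\leq\sqrt{2\pi}$. Put $j=\lceil\varepsilon^{-1}\log(1/\varepsilon)\rceil$,
$q=\varepsilon^{-4}$ and $\tau=\varepsilon^2q^{-j/2}$. Let $V$ be spanned by the eigenvectors of
$\E\nabla f\otimes\nabla f$ with eigenvalues at least $\tau^2$. Then $\dim V\leq2\pi/\tau^2$, as
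required. Let $Q$ be the orthogonal projection onto $V^\perp$, and let $Y=\sum_{k\leq j}Q\nabla f_k$.
This is the orthogonal projection of $Q\nabla f$ onto the polynomials of degree less than $j$. Hence
$\E|Y|^2\leq2\pi$ and $\E\langle Y,\theta\rangle^2\leq\tau^2$ for all $\theta\in S^{n-1}$. By Lemma
\ref{lem:sudakov} with $r=q$, and by \eqref{eq:hyper},
\[ \E|Y|^2=\E\langle\nabla f,Y\rangle\leq\E f(Y)\leq C(q^{-1/2}+q^{j/2}\tau)\leq C'\varepsilon^2. \]
Let $\tilde f=\sum_ke^{-\varepsilon k}f_k$ be the image of $f$ under the Ornstein--Uhlenbeck semigroup
at time $\varepsilon$. Treating degrees up to $j$ and above $j$ separately, we get
\[ \E(\tilde f-\E_V\tilde f)^2\leq\E|Y|^2+e^{-2\varepsilon j}\Var f\leq C\varepsilon^2. \]
By Mehler's formula and Jensen's inequality, $\tilde f\geq e^{-\varepsilon}f$. Since $\E\tilde f=\E f$,
it follows that $\E|f-\tilde f|\leq2\varepsilon$. The triangle inequality completes the proof.
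\end{proof}

Now let $K$ be a symmetric convex set with gauge $f$ and total influence $I$. We may assume that
$\gamma_n(K)\geq\varepsilon$. Then $\varepsilon B_2^n\subseteq K$, so $\Var f\leq\varepsilon^{-2}$, and
Chebyshev's inequality gives $\E f\leq1+\varepsilon^{-3/2}$. Let $h=\varepsilon/(8(1+I))$. By
\eqref{eq:growth} we have $\gamma_n((1+2h)K\setminus K)\leq\varepsilon/2$. Proposition \ref{prop:junta}
provides a subspace $V$ with
\[ \E|f-\E_Vf|\leq\varepsilon h/2,\qquad\dim V\leq\exp\big(C(\varepsilon)(1+I)\log^2(2+I)\big). \]
By Markov's inequality, the symmetric convex cylinder $\{\E_Vf\leq1+h\}$ differs from $K$ on a set of
measure at most $\varepsilon$.

\end{document}
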